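# Real Places and the Isotropy of Quadratic Forms on Curves over Number Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which quadratic forms of dimension at least 9 over the function field of a curve over a number field are isotropic. Besides isotropy at the closed points there is exactly one further condition, a parity condition coming from the real places. In particular the local-global principle holds over $\mathbb Q(t)$ in these dimensions and $u(\mathbb Q(t))=8$, while over $\mathbb Q(\sqrt2)(t)$ the principle fails in all of them.

AMS Subject Classification: 11E04, 11E81, 11P55, 14H05

Keywords: isotropy, local-global principle, real places, u invariant

## Introduction

The Hasse–Minkowski theorem decides whether a quadratic form over a number field $k$ is isotropic. It is an old problem to do the same over the function field of a curve over $k$, even for forms of large dimension over $\mathbb Q(t)$. When $k$ is totally imaginary one expects every large form to be isotropic, and Lieblich, Parimala and Suresh [LPS] deduced this from a conjecture of Colliot-Thélène. When $k$ has real places there can be anisotropic forms of every dimension, so one needs a criterion.

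The closest earlier results treat forms $\varphi\perp\langle -f\rangle$, where $\varphi$ has dimension at least 5 and is defined over $k$. They are due to Pourchet [Po] for $k(t)$ and to Benoist [Be] for all curves. Benoist found that the answer involves a line bundle with prescribed behavior on the real locus. Below we give a criterion for arbitrary forms of dimension at least 9, and our parity condition is of the kind he found.

Our reference for quadratic forms is [La]. Throughout, $C$ is a smooth projective geometrically connected curve of genus $g$ over a number field $k$, and $F=k(C)$. A closed point $P$ has residue field $k(P)$, completion $F_P$ and uniformizer $\pi$. For any quadratic map $q$ we put $b(x,y)=q(x+y)-q(x)-q(y)$. We use both theorems of Springer. A form over $F_P$ is isotropic exactly when one of its two residue forms is, and an anisotropic form stays anisotropic over extensions of odd degree. As in [EL], $u(F)$ is the supremum of the dimensions of anisotropic forms which are torsion in the Witt group.

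Three substantial results are used without proof. The first is Witt's theorem ([Wi] Satz 22): a form of dimension at least 3 over the function field of a real curve is isotropic if it is indefinite at almost all real points. The second says that forms of dimension at least 9 over the function field of a $p$-adic curve are isotropic ([PS] for odd $p$, [Le] for all $p$).

The third is the decoupling theorem of Guo, Oh, Zhang and Zorin-Kranich ([GOZZ] Theorem 1.1 and Corollary 2.1). Let $Q=(Q_1,\dots,Q_r)$ be integral quadratic forms in $n$ variables, and let $\theta\ge0$. Consider the triples $(d,s,\nu)$ for which there are a $d$ dimensional subspace of $\mathbb R^n$ and an $s$ dimensional space of vectors $\alpha\in\mathbb R^r$ such that the forms $\alpha\cdot Q$, restricted to the subspace, together depend on only $\nu$ linear coordinates. Let $\gamma$ be the maximum of $(2d-\nu)\theta/2-2(r-s)$ over these triples. Then, with $e(z)=e^{2\pi iz}$,
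$$\int_{[0,1]^{r+n}}\Big|\sum_{x\in\mathbb Z^n\cap[0,B]^n}e(\alpha\cdot Q(x)+\xi\cdot x)\Big|^{2+\theta}d\alpha\,d\xi\ \ll_\varepsilon\ B^{n+\gamma+\varepsilon}.\tag{1}$$

## The result.

Over any ground field of characteristic not 2, a **quadratic bundle** on a curve will mean a vector bundle $E$ of rank $m\ge9$, a line bundle $L$, and a quadratic map $q:E\to L$ with the following property. Over the completed local ring at each closed point, after trivializing $L$,
$$q\cong\psi_0\perp\pi\psi_1,\qquad \psi_0,\psi_1\text{ unimodular},\qquad \operatorname{rank}\psi_0\ge m/2 .$$
The point is **degenerate** if $\psi_1\neq0$. A **model** of a form over $F$ is a quadratic bundle on $C$ with that generic fiber, such that the reduction of $\psi_0$ is isotropic over $k(P)$ for every $P$.

Let $v$ be a real place of $k$ and $Y$ a connected component of $C(k_v)$, so that $Y$ is a circle. For a line bundle $\Lambda$ on $C_{k_v}$, let $\mathrm{cl}_Y(\Lambda)\in\mathbb Z/2$ be 0 if $\Lambda$ is orientable along $Y$ and 1 otherwise. This is the parity of the number of points on $Y$ of a divisor of $\Lambda$.

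Given a model, call $Y$ **Lorentzian** if every fiber over $Y$ is nondegenerate of signature $(m-1,1)$ or $(1,m-1)$. In such a fiber, the vectors on which $q$ has the minority sign form two opposite convex cones. Put $\tau(Y)=1$ if going once around $Y$ exchanges the two cones, and $\tau(Y)=0$ otherwise.

**Theorem 1.** *A nondegenerate quadratic form $q$ of dimension at least 9 over $F$ is isotropic if and only if both of the following hold.*

*a) $q$ is isotropic over $F_P$ for every closed point $P$ of $C$.*

*b) There is a line bundle $\Lambda$ on $C$ with $\mathrm{cl}_Y(\Lambda)=\tau(Y)$ for every Lorentzian component $Y$ at every real place.*

*Condition a) implies that $q$ has a model, and any model may be used in b).*

Here is the plan. For a divisor $D$, a model gives a system of quadratic forms over $k$,
$$Q_D:H^0(E(D))\to H^0(L(2D)),$$
and we look for a nonzero zero of it. For large $D$ there are about $m/2>4$ variables per equation. By Springer's theorem a zero over an odd degree extension of $k$ is enough, as in Leep's treatment of $p$-adic fields [Le].

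Kim and Yeon [KY] have recently brought the circle method for $r$ quadratic forms down to $4r+1$ variables. Our systems are very singular, however. Evaluation at a point of $C$ gives a linear combination of rank at most $m$, so the rank hypotheses of [Bi] and [RM] fail. We therefore derive from (1) a Hasse principle under a weaker hypothesis, and check that hypothesis for $Q_D$. It then remains to find one $D$ for which $Q_D$ has nonsingular local zeros. This is where b) is needed.

We begin with models.

**Lemma 2.** *If $q$ satisfies a), it has a model. For any model and any real place $v$, the following hold.*

*i) All nondegenerate real fibers are indefinite. Every component which is not Lorentzian contains a nondegenerate point whose fiber has Witt index at least 2.*

*ii) If $Y$ is Lorentzian then $\mathrm{cl}_Y(L)=0$, and $\mathrm{cl}_Y(M)=\tau(Y)$ for every isotropic line subbundle $M\subset E_{k_v}$.*

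*Proof.* Diagonalize $q$. At points where all entries are units, use the standard lattice, whose reduction is isotropic by a). At each remaining point write $q\cong\psi_0\perp\pi\psi_1$ over $F_P$. Changing the local generator of $L$ by $\pi$ exchanges the two parts, so we may assume $\operatorname{rank}\psi_0\ge m/2$. If the reduction of $\psi_0$ is anisotropic, then a) shows that $\pi\psi_1$ contains a hyperbolic plane over $F_P$, and we move this plane into $\psi_0$. These local lattices define a model.

Algebraic points are dense in $C(k_v)$ and the fibers over them are isotropic. This proves the first claim of i), and the second for components with no degenerate point. At a real degenerate point, $\psi_0$ is indefinite of rank at least 5. Up to sign it has at least three positive entries and one negative entry. On one side of the point, $\pi\psi_1$ contributes another negative entry.

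In ii), the majority sign orients $L$. The two rays of a fiber of $M$ lie on the boundaries of the two opposite cones, so the rays are exchanged exactly when the cones are. ∎

A **system** is a quadratic map $Q:W\to T$ of finite dimensional vector spaces. We write $n=\dim W$ and $r=\dim T\geq1$. A zero $x$ is **nonsingular** if $b(x,\cdot):W\to T$ is onto. For subspaces $W_1,W_2\subset W$, let $b(W_1,W_2)$ be the span of the corresponding values of $b$.

Fix $\lambda=17/4$; what matters is that $4<\lambda<9/2$. We call $Q$ **robust** if, after extending scalars to an algebraically closed field,
$$\lambda\operatorname{codim}b(W_1,W_2)\le\operatorname{codim}W_1+\operatorname{codim}W_2\quad\text{for all }W_1,W_2.$$
This does not depend on the algebraically closed field chosen. It implies $b(W,W)=T$.

A direct sum of robust systems on $W'$ and $W''$ is robust. To see this, let $W_i'=W_i\cap W'$ and let $W_i''$ be the image of $W_i$ in $W''$. Then $b(W_1,W_2)$ contains $b(W_1',W_2')$ and projects onto $b(W_1'',W_2'')$, and we add the two inequalities.

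Suppose now that $Q$ is a robust integral system. Let $\omega\ge0$ be a nonzero smooth function of compact support on $\mathbb R^n$. For large $B$ put
$$S(\alpha,\xi)=\sum_{x\in\mathbb Z^n}\omega(x/B)\,e(\alpha\cdot Q(x)+\xi\cdot x),\qquad S(\alpha)=S(\alpha,0).$$
For $\delta>0$, let $\mathfrak M\subset(\mathbb R/\mathbb Z)^r$ consist of the points $a/l+z$ with $a\in\mathbb Z^r$, $\gcd(a,l)=1$, $1\le l\le B^\delta$ and $|z|\le B^{\delta-2}$. Put $\theta=4/\lambda<1$.

**Lemma 3.** *We have $\int_{[0,1]^r}|S(\alpha)|^\theta d\alpha\ll B^{n\theta-2r+\varepsilon}$. Moreover, for $0<\delta<1$ and large $B$, we have $|S(\alpha)|\le B^{n-\delta/(3n)}$ outside $\mathfrak M$.*

*Proof.* Let $(d,s,\nu)$ be a triple as in (1). Take $W_1$ to be the $d$ dimensional subspace, and $W_2\subset W_1$ the common kernel of the $\nu$ coordinates. Robustness gives $\lambda s\le2(n-d)+\nu$. Hence $\gamma\le n\theta-2r$.

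Translating the box in (1) only shifts $\xi$ and multiplies the sum by a number of modulus one. Fourier inversion of $\omega$ and Minkowski's inequality therefore give
$$\iint|S(\alpha,\xi)|^{2+\theta}d\alpha\,d\xi\ll B^{n+n\theta-2r+\varepsilon}.\tag{2}$$

We next remove $\xi$. Let $A(\alpha)$ be the matrix of $\alpha\cdot b$, and let $\|\cdot\|$ denote distance to the integer lattice. Write $|S(\alpha,\xi)|^2=\sum_hc_he(\xi\cdot h)$, so that
$$|c_h|=\Big|\sum_x\omega\big((x+h)/B\big)\,\omega(x/B)\,e(x\cdot A(\alpha)h)\Big|.$$
This vanishes unless $|h|\ll B$. By Poisson summation it is $O\big(B^n(1+B\|A(\alpha)h\|)^{-n-1}\big)$.

Fix a small $\eta>0$, and let $N(\alpha)$ count the $h$ with $|h|\le\eta B$ and $\|A(\alpha)h\|\le\eta/B$. For these $h$ there is no cancellation, and $|c_h|\gg B^n$. For $R\ge1$, the number of $h$ with $|h|\ll B$ and $\|A(\alpha)h\|\le R/B$ is $O(R^nN(\alpha))$. This follows by dividing the range of $(h,A(\alpha)h)$ into $O(R^n)$ small boxes and taking differences within each box. With $\Phi=\sum|c_h|$, we obtain
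$$\sup_\xi|S(\alpha,\xi)|^2\le\Phi\ll B^nN(\alpha),\qquad\int|S(\alpha,\xi)|^4d\xi=\sum|c_h|^2\gg B^n\Phi .$$
It follows that
$$\int|S(\alpha,\xi)|^{2+\theta}d\xi\ \ge\ \Phi^{(\theta-2)/2}\int|S(\alpha,\xi)|^4d\xi\ \gg\ B^n\Phi^{\theta/2}\ \ge\ B^n|S(\alpha)|^\theta .$$
With (2), this proves the first claim.

The second claim is Weyl's inequality. Put $\kappa=\delta/(3n)$ and suppose $|S(\alpha)|>B^{n-\kappa}$. Then $N(\alpha)\gg B^{n-2\kappa}$. Fix $i$ and take differences along a suitable line parallel to the $i$th axis. We get $\gg B^{1-2\kappa}$ integers $t$ with $|t|\le2\eta B$ such that $\|t\zeta\|\le2\eta/B$ for every entry $\zeta$ of the $i$th column of $A(\alpha)$. One of these integers, $t_i$, satisfies $0<t_i\ll B^{2\kappa}$.

Write $\zeta=a/t_i+z$ with $|z|\le2\eta/(Bt_i)$. For each of our $t$ we have $\|ta/t_i\|<1/t_i$. So $ta/t_i$ is an integer and $|tz|\le2\eta/B$. The largest $|t|$ gives $|z|\ll B^{2\kappa-2}$. Thus $A(\alpha)$ is within $O(B^{2\kappa-2})$ of a rational matrix with denominator $O(B^{2n\kappa})$. Since $b(W,W)=T$, the vector $\alpha$ is a fixed rational linear function of $A(\alpha)$. Hence $\alpha\in\mathfrak M$. ∎

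**Theorem 4.** *A robust system over a number field which has a nonsingular zero over every completion has a nonzero rational zero.*

*Proof.* Restrict scalars to $\mathbb Q$. Over $\mathbb C$ the new system is a direct sum of conjugates of the old one, so it is robust. It still has nonsingular local zeros. We may thus assume $Q$ is integral.

Choose $\omega$ positive at a nonsingular real zero, and supported where $Q$ is a submersion. Then $\omega(0)=0$, so it suffices to show that $\int S(\alpha)d\alpha>0$ for large $B$. Put
$$G(a/l)=l^{-n}\sum_{x\bmod l}e(a\cdot Q(x)/l),\qquad I(z)=\int\omega(x)e(z\cdot Q(x))dx.$$
The image of $\omega\,dx$ under $Q$ has a smooth compactly supported density which is positive at 0. So $I$ decays rapidly and $\int I>0$.

Fix $\delta>0$ with $(2r+1)\delta<\theta(1-2\delta)$. The boxes making up $\mathfrak M$ are disjoint and have total measure $O(B^{(2r+1)\delta-2r})$. On them, splitting into residue classes gives
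$$S(a/l+z)=B^nG(a/l)I(B^2z)+O(B^{n-1+2\delta}).\tag{3}$$
Take $\theta$th powers in (3) and integrate over $\mathfrak M$. Lemma 3 and our choice of $\delta$ give, with $R=B^\delta$,
$$\sum_{l\le R}\ \sum_{a\bmod l,\ \gcd(a,l)=1}|G(a/l)|^\theta\ll R^\varepsilon .$$

Now $|G(a/l)|^2$ is at most the reciprocal of the order of the image of $A(a)$ on $(\mathbb Z/l)^n$. This order is $\gg l$, because $a$ is a fixed rational linear function of $A(a)$. So $G(a/l)\ll l^{-1/2}$. Since $\theta<1$, dyadic summation shows that the singular series $\mathfrak S=\sum G(a/l)$ converges absolutely. It is therefore the product of the $p$-adic densities. Each of these is positive by Hensel's lemma, and so $\mathfrak S>0$.

By (3), the integral of $S$ over $\mathfrak M$ is $B^{n-2r}(\mathfrak S\int I+o(1))$. By the two parts of Lemma 3, the integral over the complement is $O(B^{n-2r-(1-\theta)\delta/(3n)+\varepsilon})$. ∎

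The same hypothesis takes care of the good primes. The next argument follows Heath-Brown [HB].

**Lemma 5.** *A robust system over a field of odd order $f$ has a nonsingular zero once $f$ exceeds a bound depending only on $n$ and $r$.*

*Proof.* Put $\sigma=2/\lambda<1/2$. Let $U\subset W$ have codimension $c$. Consider the locus of $\beta\in T^*$ for which $\beta Q|_U$ has rank $\rho$. Its tangent vectors at $\beta$ give forms which vanish on the radical of $\beta Q|_U$, a subspace of codimension $c+\rho$ in $W$. By robustness the locus has dimension at most $\sigma(c+\rho)$. Its degree is bounded, so it has $O(f^{\sigma(c+\rho)})$ rational points.

For such a $\beta$, the Gauss sum of $\beta Q$ over $U$ has modulus $f^{n-c-\rho/2}$. Hence $Q$ has $O(f^{n-r-c+\sigma c})$ zeros in $U$. When $U=W$, only $\beta=0$ has rank 0, and the number of zeros is $f^{n-r}(1+O(f^{\sigma-1/2}))$.

A singular zero lies in the radical of some $\beta Q$ of rank $c\ge1$. The number of singular zeros is therefore
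$$\ll\sum_{c\ge1}f^{\sigma c}f^{n-r-c+\sigma c}\ll f^{n-r+2\sigma-1},$$
which is of smaller order. ∎

Our next task is to show that $Q_D$ is robust. For this we work with a quadratic bundle over any algebraically closed field of characteristic not 2. Write $W=H^0(E(D))$ and $T=H^0(L(2D))$. The following lemma is the reason for requiring $\operatorname{rank}\psi_0\ge m/2$.

**Lemma 6.** *Let $Z=\sum n_PP$ with all $n_P\ge1$, and put $Z'=\sum(\lfloor n_P/2\rfloor+1)P$. Suppose $W\to H^0(E(D)|_{Z'})$ is onto. If $c=\operatorname{codim}W_1+\operatorname{codim}W_2$, then the image of $b(W_1,W_2)$ in $H^0(L(2D)|_Z)$ has codimension at most $2c/m$.*

*Proof.* At a point $P$ of $Z$, let $E_0\oplus E_1$ be the decomposition underlying $\psi_0\perp\pi\psi_1$, with ranks $m_0$ and $m_1$. Filter it by
$$\mathcal F^{2a}=\pi^aE_0\oplus\pi^aE_1,\qquad\mathcal F^{2a+1}=\pi^{a+1}E_0\oplus\pi^aE_1 .$$
The quotient $G_j=\mathcal F^j/\mathcal F^{j+1}$ has dimension $m_0$ for even $j$ and $m_1$ for odd $j$. The values of $b$ on $\mathcal F^j\times\mathcal F^l$ vanish to order at least $(j+l)/2$. When $j+l=2i$, the coefficient of $\pi^i$ is a perfect pairing of $G_j$ with $G_l$.

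Order the points of $Z$, and filter $W$ by applying these filtrations at one point after another, each up to $\mathcal F^{n_P+1}$. By hypothesis the successive quotients are the spaces $G_j$, for each $P$ and $0\le j\le n_P$. Each of $W_1,W_2$ induces a subspace of $G_j$. Let $c_j=c_j(P)$ be the sum of their two codimensions. The sum of all the $c_j(P)$ is at most $c$.

Call $(P,i)$, with $0\le i<n_P$, *missed* if the subspace of $G_j$ induced by $W_1$ is orthogonal to the subspace of $G_l$ induced by $W_2$ whenever $j+l=2i$ and $0\le j,l\le n_P$. If $(P,i)$ is not missed, then some element of $b(W_1,W_2)$ vanishes on $Z$ at the earlier points and has order exactly $i$ at $P$. Such elements are independent on $Z$. So it suffices to show that at most $2c/m$ pairs are missed.

Suppose $(P,i)$ is missed. Then $c_i\ge\dim G_i$, and if $i$ is odd we also have $c_{i-1}+c_{i+1}\ge2m_0$. Put $\mu=m/(2m_0)\le1$. We get
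$$\mu c_i\ge\frac m2\quad(i\text{ even}),\qquad c_i+\frac{1-\mu}2(c_{i-1}+c_{i+1})\ge\frac m2\quad(i\text{ odd}).$$
Add these inequalities over all missed pairs. Each $c_j(P)$ occurs with total weight at most 1, which gives the bound. ∎

We need robustness uniformly over the reductions of $C$, so we keep track of what the bound on $D$ depends on. If a bundle $V$ is globally generated, then $H^1(V(\Delta))=0$ whenever $\deg\Delta\ge2g-1$.

Choose $D_1$ with $E(D_1)$ globally generated, and put $e_0=\deg D_1+2g-1$. Choose $D_0$ of degree at least $e_0$ and $x_0\in H^0(E(D_0))$ such that $b(x_0,\cdot):E\to L(D_0)$ is onto. A general section of a globally generated twist will do, since the radicals of the fibers have codimension at least 5. Let $N$ be the kernel of this map, and choose $D_2$ with $N(D_2)$ globally generated. We call $D_0,D_1,D_2,x_0$ **auxiliary data**. For a model over $k$ they can be chosen over $k$.

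**Proposition 7.** *$Q_D$ is robust once $\deg D$ exceeds a bound depending only on $g$ and the degrees of $L,D_0,D_1,D_2$.*

*Proof.* Let $s=\operatorname{codim}b(W_1,W_2)$ and $c=\operatorname{codim}W_1+\operatorname{codim}W_2$, and suppose $\lambda s>c$. Pick a point $P$ and apply Lemma 6 with $Z=(2\deg D-2e_0-1)P$. Its hypothesis holds because $\deg(D-Z')=e_0$. We obtain
$$s\le2c/m+h^0(L(2D-Z))\le2c/m+h,\qquad h=\max(0,\deg L+2e_0+2).$$
As $2\lambda/m\le17/18$, it follows that $s\le18h$ and $c\le18\lambda h$.

Each $\beta\in T^*$ which annihilates $b(W_1,W_2)$ gives a form $\beta Q$ of rank at most $c$. The common radical of these forms has codimension at most $sc$, which is bounded independently of $D$. For large $D$ this radical therefore contains $yx_0$ for some nonzero $y\in H^0(\mathcal O(D-D_0))$. Now let $Z$ be the zero divisor of $y$. For large $D$ we have $H^1(N(D))=0$, and so
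$$b(W_1,W_2)\supset b(yx_0,W)=y\,H^0(L(D+D_0))=H^0(L(2D-Z)).$$

Thus $s$ is at most the codimension of the image of $b(W_1,W_2)$ on $Z$. Lemma 6 applies again, since $\deg Z'\le\deg Z\le\deg D-e_0$. It gives $s\le2c/m\le c/\lambda$, a contradiction. ∎

We turn to the remaining places. Here we construct nonsingular zeros by projection from a given isotropic vector, a device also used in [Be].

**Lemma 8.** *Fix a model and a field $K\supset k$. Let $M\subset E_K$ be an isotropic line subbundle which nowhere lies in the radical of the fiber. Let $\Gamma$ be a reduced divisor on $C_K$ at whose points the fibers are nondegenerate of Witt index at least 2. If $\deg\Delta$ is large enough and*
$$\mathcal O(D)\cong L\otimes M^{-1}(2\Delta-\Gamma)$$
*on $C_K$, then $Q_D$ has a nonsingular zero over $K$.*

*Proof.* At each $P\in\Gamma$ choose an isotropic line $\ell_P\ne M_P$ orthogonal to $M_P$. Let $E'\subset E_K$ be the sheaf of sections whose value at each such $P$ lies in $\ell_P$. Take $\deg\Delta$ so large that $E'(\Delta)$ is globally generated and $H^1(E'(\Delta))=0$.

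Let $y\in H^0(E\otimes M^{-1})$ be the inclusion of $M$. For $w\in H^0(E'(\Delta))$ put
$$t=b(w,y),\qquad x=tw-q(w)y.$$
Then $q(x)=0$. Both $t$ and $q(w)$ vanish on $\Gamma$, so $x$ is a section of $E(D)$.

Choose $w$ general. In each fiber off $\Gamma$, the equations $t=q(w)=0$ have codimension 2. So $t$ and $q(w)$ have no common zero off $\Gamma$. Also, at each $P\in\Gamma$ the section $t$ has a simple zero and $w(P)$ spans $\ell_P$.

We claim that $x$ nowhere lies in the radical. Off $\Gamma$, either $b(x,y)=t^2\ne0$ or $x$ is a nonzero multiple of $y$. At $P\in\Gamma$ the fiber is nondegenerate, and $(t/\pi)w-(q(w)/\pi)y$ is nonzero because $\ell_P\ne M_P$. This proves the claim, so $b(x,\cdot):E(D)\to L(2D)$ is onto. Let $X$ be its kernel. We must show $H^1(X)=0$.

Differentiating $x$ with respect to $w$ gives a map of sheaves
$$E'(\Delta)\to X,\qquad w'\mapsto b(w',y)w+tw'-b(w,w')y.$$
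On the generic fiber, its kernel lies in the span of $w$ and $y$. It sends $w$ to $2x$ and $y$ to 0, so it has rank $m-1$, which is the rank of $X$. Its cokernel is therefore torsion. Hence $H^1(X)$ is a quotient of $H^1(E'(\Delta))=0$. ∎

**Proposition 9.** *Suppose $q$ satisfies a) and b). Let $D_*$ be a divisor of the line bundle in b), and let $H$ be an ample divisor on $C$. For each place $v$ of $k$, the system $Q_{D_*+2jH}$ has a nonsingular zero over $k_v$ for all sufficiently large $j$.*

*Proof.* The form $q$ is isotropic over $k_v(C)$. For finite $v$ this is [PS] and [Le]. For real $v$ it follows from Witt's theorem and Lemma 2, and for complex $v$ from Tsen's theorem.

An isotropic quadric is rational, so it satisfies weak approximation. At each degenerate point, $\psi_0$ has a primitive isotropic vector by Hensel's lemma. Approximating these vectors gives a subbundle $M$ as in Lemma 8. Put $\Lambda'=L\otimes M^{-1}(-D_*)$. It now suffices to write
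$$\Lambda'\cong\mathcal O(\Gamma-2\Delta_0)$$
with $\Gamma$ as in Lemma 8, for then we can take $\Delta=\Delta_0+jH$.

If $v$ is not real, every nondegenerate fiber has Witt index at least 2. We take $\Gamma$ to be a general divisor of $\Lambda'(2j_0H)$ for a large $j_0$.

Let $v$ be real. By b) and Lemma 2, $\Lambda'$ is orientable on every Lorentzian component. On each component where it is not orientable, Lemma 2 provides a nondegenerate point of Witt index at least 2. Let $\Gamma_1$ be the sum of these points. Then $\Lambda'(-\Gamma_1)$ has a nowhere vanishing continuous section over $C(k_v)$.

Remove one nonreal nondegenerate point from $C_{k_v}$ to get an affine curve. By Stone–Weierstrass we can approximate the continuous section by a regular section on this affine curve. After a small perturbation, the regular section vanishes at no real point and at no degenerate point. Write its divisor on $C_{k_v}$ as $\Gamma_2-2\Delta_0$ with $\Gamma_2$ reduced. The points of $\Gamma_2$ are nondegenerate and have residue field $\mathbb C$, so $\Gamma=\Gamma_1+\Gamma_2$ works. ∎

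We can now put the pieces together.

*Proof of Theorem 1.* If $q$ is isotropic, then a) is clear. An isotropic vector spans a line subbundle of any model, and this subbundle satisfies b) by Lemma 2.

Conversely, fix a model satisfying b), auxiliary data for it, and $D_*,H$ as in Proposition 9. Choose a finite set $\Sigma$ of places, containing the archimedean and dyadic ones, such that $C$ has good reduction outside $\Sigma$ and all these objects extend over the ring of $\Sigma$-integers.

Being a quadratic bundle means that the cokernel of $E\to E^*\otimes L$ is a vector bundle of rank at most $m/2$ on a reduced divisor. This property, and the surjectivity and global generation required of auxiliary data, persist in almost all reductions. We enlarge $\Sigma$ so that they persist at every $v\notin\Sigma$.

Now take $D=D_*+2jH$ with $j$ large. By Proposition 9, $Q_D$ has a nonsingular zero over $k_v$ for every $v\in\Sigma$. On all fibers $H^1(E(D))=H^1(L(2D))=0$, so forming $Q_D$ commutes with reduction outside $\Sigma$. By Proposition 7, whose bound is the same on all fibers, $Q_D$ and all these reductions are robust.

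By Lemma 5 and Hensel's lemma, $Q_D$ has a nonsingular zero over $k_v$ for all but finitely many $v$. At each exceptional place it has one over every unramified extension of large degree. By weak approximation and Krasner's lemma, there is an extension $K/k$ of large odd degree in which all the exceptional places are inert. Then $Q_D$ has a nonsingular zero over every completion of $K$.

By Theorem 4 it has a nonzero zero over $K$. So $q$ is isotropic over $K(C)$, and by Springer's theorem it is isotropic over $F$. ∎

**Corollary 10.**

*i) If $k$ has at most one real place, a form of dimension at least 9 over $k(t)$ is isotropic if and only if it is isotropic at every closed point of $\mathbb P^1_k$.*

*ii) $u(F)=8$, whether or not $F$ is formally real.*

*iii) If $q$ is a form over $F$ of dimension at least 3 and some multiple of $q$ is isotropic, then $q\perp q\perp q$ is isotropic.*

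*Proof.* In i) there is at most one real component, and $\mathcal O(1)$ is not orientable on it. So b) always holds.

For ii), let $q$ be torsion of dimension at least 9. Its residue forms have signature zero at all real places, and at each point one of them has dimension at least 5. So a) holds by Hasse–Minkowski. There are no Lorentzian components, and hence $q$ is isotropic.

For the lower bound, fix a closed point $P$ and a prime of $k$ which splits completely in $k(P)$. Let $\varphi$ be the norm form of a quaternion algebra over $k$ ramified exactly at this prime and at one other finite prime. Then $\varphi$ is torsion and is anisotropic over $k(P)$. So $\varphi\perp\pi\varphi$ is an anisotropic torsion form of dimension 8.

In iii), at each closed point some residue form of $q$ has dimension at least 2 and is indefinite at all real places of $k(P)$. Three copies of it are isotropic, so $q\perp q\perp q$ satisfies a). At a general real point this form has Witt index at least 3, so there are no Lorentzian components. ∎

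The form $\langle1,-7,t\rangle$ over $\mathbb Q(t)$ shows that two copies do not suffice in iii). We finish by showing that neither condition b) nor the bound on the dimension can be dropped from Theorem 1.

**Proposition 11.**

*i) Let $k=\mathbb Q(\sqrt2)$ and $a=\sqrt2$. In every dimension $m\ge9$, the form*
$$\langle a,1\rangle\perp(t^2+1)\langle-a,1,\dots,1\rangle$$
*is isotropic at every closed point of $\mathbb P^1_k$ and over every $k_v(t)$, but it is anisotropic over $k(t)$.*

*ii) The 8 dimensional torsion form $\langle1,-2\rangle\otimes\langle1,t,3,3(t^2-1)\rangle$ is isotropic at every closed point of $\mathbb P^1_{\mathbb Q}$, but it is anisotropic over $\mathbb Q(t)$.*

*Proof.* The form in i) is indefinite at every real point. At $t^2+1=0$ it has a residue form of dimension at least 7 over a totally imaginary field. The local claims follow from Hasse–Minkowski and the theorems quoted in the Introduction.

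A zero over $k(t)$ would give binary forms $x,y$ of some degree $d$ and $z,w_i$ of degree $d-1$, with no common zero, such that
$$ax^2+y^2+(t_0^2+t_1^2)\Big(-az^2+\sum w_i^2\Big)=0.$$
At the place where $a<0$, a real zero of $x$ would be a common zero. So $d$ is even. At the place where $a>0$, the same reasoning applies to $z$, so $d-1$ is even. This is a contradiction.

In ii), at each closed point one residue form has dimension at least 6 and signature zero at all real places, so it is isotropic. For the 3-adic Gauss valuation, the residue forms are $\langle1,1\rangle\otimes\langle1,t\rangle$ and $\langle1,1\rangle\otimes\langle1,t^2-1\rangle$ over $\mathbb F_3(t)$. Their residue forms at $t=0$ and $t=1$, respectively, show that both are anisotropic. ∎

## References

[Be] Benoist, O. *The Pythagoras number of fields of transcendence degree 1 over $\mathbb Q$*, arXiv:2506.21380 (2025)

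[Bi] Birch, B. J. *Forms in many variables*, Proc. Roy. Soc. London Ser. A **265** (1962), 245–263

[EL] Elman, R.; Lam, T. Y. *Quadratic forms and the u-invariant I*, Math. Z. **131** (1973), 283–304

[GOZZ] Guo, S.; Oh, C.; Zhang, R.; Zorin-Kranich, P. *Decoupling inequalities for quadratic forms*, Duke Math. J. **172** (2023), 387–445

[HB] Heath-Brown, D. R. *Zeros of systems of p-adic quadratic forms*, Compositio Math. **146** (2010), 271–287

[KY] Kim, W.; Yeon, K. *On systems of quadratic forms in many variables*, arXiv:2611.40098 (2026)

[La] Lam, T. Y. "Introduction to Quadratic Forms over Fields", Amer. Math. Soc., Providence 2005

[Le] Leep, D. B. *The u-invariant of p-adic function fields*, J. Reine Angew. Math. **679** (2013), 65–73

[LPS] Lieblich, M.; Parimala, R.; Suresh, V. *Colliot-Thélène's conjecture and finiteness of u-invariants*, Math. Ann. **360** (2014), 1–22

[PS] Parimala, R.; Suresh, V. *The u-invariant of the function fields of p-adic curves*, Annals of Math. **172** (2010), 1391–1405

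[Po] Pourchet, Y. *Sur la représentation en somme de carrés des polynômes à une indéterminée sur un corps de nombres algébriques*, Acta Arith. **19** (1971), 89–104

[RM] Rydin Myerson, S. L. *Quadratic forms and systems of forms in many variables*, Invent. Math. **213** (2018), 205–235

[Wi] Witt, E. *Theorie der quadratischen Formen in beliebigen Körpern*, J. Reine Angew. Math. **176** (1937), 31–44
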